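\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rowspan}{rowspan}
\DeclareMathOperator{\sgn}{sgn}

\title{The $m=4$ amplituhedron is a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The amplituhedron $\cA_{n,k,m}(Z)$ is the image of the totally nonnegative Grassmannian under a linear map given by a positive matrix $Z$. It is expected to be homeomorphic to a closed ball. We prove this for all $n$, $k$ and $Z$ when $m=4$, the case that governs scattering amplitudes, and when $m=2$. The proof uses a fixed collection of minors that detects the boundary, together with a perturbation by the totally positive semigroup. We also show that these minors no longer detect the boundary for any even $m\geq 6$. This disproves the winding conjecture of Arkani-Hamed, Thomas and Trnka for those values of $m$.
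\end{abstract}

\maketitle

\section{Introduction}

Let $k,m\geq 1$ and $n\geq k+m$ be integers, and put $d=k+m$ and $N=km$. We regard a point of the real Grassmannian $\Gr(k,n)$ as the row span of a $k\times n$ matrix $C$, with maximal minors $\Delta_J(C)$. The \emph{totally nonnegative Grassmannian} $\Gr^{\geq0}(k,n)$ consists of the points that have a representative with all $\Delta_J(C)\geq0$. Strict inequalities define $\Gr^{>0}(k,n)$. Call an $n\times d$ matrix $Z$ \emph{positive} if its maximal minors are positive. This article concerns the topology of the \emph{amplituhedron}
\[
\cA_{n,k,m}(Z):=\{\rowspan(CZ): C\in\Gr^{\geq0}(k,n)\}\subset\Gr(k,d).
\]
Arkani-Hamed and Trnka \cite{AT} introduced this compact $N$-dimensional semi-algebraic set. For $m=4$ it encodes the tree amplitudes of planar $\mathcal N=4$ super Yang--Mills theory.

\smallskip

For $k=1$ the amplituhedron is a cyclic polytope. For $n=d$ it is a copy of $\Gr^{\geq0}(k,n)$, which Galashin, Karp and Lam \cite{GKL} proved to be a closed ball. Whether every amplituhedron is a closed ball has been a basic question about these spaces; see \cite{BGPZ,BK,GKL,KW}. The answer is known to be yes in the following cases: $m=1$ \cite{KW}; $m$ even and $Z$ cyclically symmetric \cite{GKL}; $m$ even and $n=d+1$ \cite{BGPZ}; and the twisted Vandermonde matrices $Z$ of Bloch and Karp \cite{BK}, which cover $n\leq d+2$. The proofs in \cite{BK,GKL} use a contracting flow on $\Gr^{\geq0}(k,n)$ that descends to the amplituhedron, so they need $Z$ to be adapted to the flow.

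For $m=4$ and arbitrary $Z$, the closest earlier work is that of Even-Zohar, Lakrec and Tessler \cite{ELT}. They proved the BCFW tiling conjecture, described the boundary of $\cA_{n,k,4}(Z)$, and showed that its interior is an open ball. The interior does not determine the closed space, even among polyhedra. For instance, the suspension of Mazur's contractible $4$-manifold \cite{Mazur} has interior $\RR^5$, but its boundary is not a manifold. Our main result settles the question for the closed amplituhedron.

\begin{theorem}\label{thm:main}
Let $m=4$ or $m=2$. For all $k\geq1$, all $n\geq k+m$ and every positive matrix $Z$, the amplituhedron $\cA_{n,k,m}(Z)$ is homeomorphic to a closed ball of dimension $km$.
\end{theorem}

The value of $m$ enters the proof only through the following property.

\begin{definition}\label{def:tight}
Let $m$ be even. Let $\cI$ be the collection of $m$-subsets of $[n]=\{1,\dots,n\}$ that are disjoint unions of pairs from the list $\{1,2\},\dots,\{n-1,n\},\{n,1\}$. For $I\in\cI$, let $Z_I$ be the submatrix of $Z$ in rows $I$. The \emph{boundary minors} of $Y\in\Gr(k,d)$ are
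\[
\langle Y Z_I\rangle:=\det\begin{bmatrix}Y\\ Z_I\end{bmatrix},\qquad I\in\cI .
\]
We call $(n,k,m)$ \emph{tight} if, for every positive $Z$, some boundary minor vanishes at each point of the topological boundary of $\cA_{n,k,m}(Z)$ in $\Gr(k,d)$.
\end{definition}

\begin{example}[$k=1$]
By Gale's evenness condition, the sets $I\in\cI$ index the facets of the cyclic polytope $\cA_{n,1,m}(Z)$, and $\langle YZ_I\rangle=0$ is the corresponding hyperplane. So $(n,1,m)$ is tight.
\end{example}

Every triple with $m=4$ or $m=2$ is tight by \cite{ELT} and \cite{PSW}. Theorem \ref{thm:main} is therefore a consequence of the next criterion.

\begin{theorem}\label{thm:criterion}
Let $m$ be even and let $(n,k,m)$ be tight. Then $\cA_{n,k,m}(Z)$ is homeomorphic to a closed ball for every positive $Z$.
\end{theorem}

Our starting point is the way Boretsky, Calvo Cortes and El Maazouz \cite{BCE} treat the nonnegative orthogonal Grassmannian. They certify positivity by a fixed list of minors that are subtraction-free in the parameters. They then handle a boundary point by multiplying it with a curve in Lusztig's totally positive semigroup that tends to the identity. We use both devices. The boundary minors are subtraction-free in the minors of $C$ and $Z$, so their logarithms change at a bounded rate when $Z$ moves. This lets us transport the interior of one amplituhedron to that of another. Combined with the semigroup, the transport pushes the closed amplituhedron off its own boundary. The remaining step is to show that links in the boundary are simply connected, which excludes examples like the one above. Classical recognition theorems for manifolds then finish the proof.

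\smallskip

Arkani-Hamed, Thomas and Trnka \cite{ATT} conjectured that, for every even $m$, the amplituhedron is the closure of the set where the boundary minors have prescribed signs and a certain winding number has a prescribed value; see also \cite{BL}. That winding number is locally constant where no boundary minor vanishes. Their conjecture would thus make every triple with $m$ even tight. Our last result shows that it fails beyond $m=4$.

\begin{theorem}\label{thm:counter}
Let $m\geq6$ be even and let $Z$ be any positive $(m+3)\times(m+2)$ matrix. Then $\cA_{m+3,2,m}(Z)$ has a boundary point at which no boundary minor vanishes.
\end{theorem}

We do not determine the topology of $\cA_{n,k,m}(Z)$ for the remaining values of $m$.

\subsection{Outline}
Section \ref{sec:prelim} gathers what we need about total positivity, boundary minors and manifolds. In Section \ref{sec:deform} we transport interiors and push the amplituhedron off its boundary. Section \ref{sec:links} studies links and proves Theorems \ref{thm:main} and \ref{thm:criterion}. We prove Theorem \ref{thm:counter} in Section \ref{sec:large}, and we list some open questions in Section \ref{sec:future}.

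\section{Preliminaries}\label{sec:prelim}

From now on $m$ is even, and we write $\cA(Z)$ for $\cA_{n,k,m}(Z)$.

\subsection{The totally positive semigroup}
We write $\Delta_{P,Q}(M)$ for the minor of a matrix $M$ in rows $P$ and columns $Q$. A matrix is \emph{totally positive} if all its minors are positive. The totally positive $n\times d$ matrices form a connected open set \cite{FZ}.

Let $x_i(t)=\Id_n+tE_{i,i+1}$, and let $(i_1,\dots,i_\ell)$ be a reduced word for the longest permutation of $[n]$. Put
\[
g(s):=z(s)^Tz(s),\qquad\text{where } z(s)=x_{i_1}(s)\cdots x_{i_\ell}(s).
\]
This is the type A version of the family in \cite[Section 4]{BCE}. We have $g(0)=\Id_n$, and $g(s)$ is totally positive for $s>0$ \cite{Lusztig}. By the Cauchy--Binet formula,
\begin{equation}\label{eq:semigroup}
C\,g(s)\in\Gr^{>0}(k,n)\qquad\text{for all } C\in\Gr^{\geq0}(k,n)\text{ and } s>0 .
\end{equation}

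\begin{lemma}\label{lem:TP}
If $Z$ is positive, then $Zb$ is totally positive for some $b\in\mathrm{GL}_d(\RR)$.
\end{lemma}

\begin{proof}
For small $s>0$ the matrix $Z'=g(s)^{-1}Z$ is still positive. By the Marsh--Rietsch parametrization \cite{MR} of $\Gr^{>0}(d,n)$, there is $b$ such that $Z'b$ consists of the first $d$ columns of a product of matrices $x_i(t)^T$ with $t>0$. So $Z'b$ has nonnegative minors and independent columns. By Cauchy--Binet, all minors of $Zb=g(s)Z'b$ are positive.
\end{proof}

Replacing $Z$ by $Zb$ moves $\cA(Z)$ and the zero sets of the boundary minors by an automorphism of $\Gr(k,d)$. \emph{We therefore assume from now on that $Z$ is totally positive.} The first $k$ columns of $CZ$ then have determinant $\sum_J\Delta_J(C)\Delta_{J,[k]}(Z)>0$. Hence $\cA(Z)$ lies in the chart $\{[\Id_k\,|\,y]\}$, which we identify with the Euclidean space $\RR^N$ of $k\times m$ matrices $y$. We define $\pi_Z(C)\in\RR^N$ by
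\[
\rowspan(CZ)=\rowspan[\Id_k\,|\,\pi_Z(C)].
\]
It is a smooth function of $(C,Z)$ for $C$ near $\Gr^{\geq0}(k,n)$. For a $k$-subset $J\subset[n]$, let $E_J\in\Gr^{\geq0}(k,n)$ be the coordinate subspace. We call $v_J(Z):=\pi_Z(E_J)$ a \emph{vertex} of $\cA(Z)$.

Let $\var(w)$ be the number of sign changes of a vector $w$, with zeros ignored. We use two theorems of Gantmacher and Krein; see \cite{Karp}.
\begin{equation}\label{eq:GK}
\begin{aligned}
&\text{If } w\in C \text{ and } C\in\Gr^{\geq0}(k,n),\text{ then }\var(w)\leq k-1.\\
&\text{If } wZ=0 \text{ and } w\neq0,\text{ then }\var(w)\geq d.
\end{aligned}
\end{equation}

\subsection{Boundary minors}
Fix $I\in\cI$ and write it as a union of pairs. If the pair $\{n,1\}$ is not used, every $j\notin I$ exceeds an even number of elements of $I$, and we put $\sigma_I=1$. Otherwise this number is always odd, and we put $\sigma_I=(-1)^k$. Define polynomials on $\RR^N$ by
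\[
f_{I,Z}(y):=\sigma_I\,\big\langle[\Id_k\,|\,y]\,Z_I\big\rangle\qquad\text{and}\qquad F_Z:=\prod_{I\in\cI}f_{I,Z}.
\]
Cauchy--Binet gives the subtraction-free formula
\begin{equation}\label{eq:subfree}
f_{I,Z}(\pi_Z(C))=\frac{\sum_{J\cap I=\emptyset}\Delta_J(C)\,\Delta_{J\cup I,[d]}(Z)}{\sum_J\Delta_J(C)\,\Delta_{J,[k]}(Z)} .
\end{equation}
In particular $f_{I,Z}\geq0$ on $\cA(Z)$, and $f_{I,Z}>0$ on $\pi_Z(\Gr^{>0}(k,n))$. Also $F_Z$ vanishes at every vertex $v_J(Z)$, since some $I\in\cI$ meets $J$.

We rely on two published results about amplituhedra.

\begin{theorem}[{\cite[Section 8]{ELT}, \cite[Theorem 5.1]{PSW}}]\label{thm:tight}
The triples $(n,k,4)$ and $(n,k,2)$ are tight.
\end{theorem}

For $m=4$ this is the description of the boundary in \cite{ELT}. For $m=2$, write $\langle i\,j\rangle$ for $\langle YZ_{\{i,j\}}\rangle$. The result of \cite{PSW} says that $\cA(Z)$ is the closure of the set where all $f_{I,Z}>0$ and $\var(\langle1\,2\rangle,\dots,\langle1\,n\rangle)=k$. Where all $f_{I,Z}>0$, the end terms of this sequence are nonzero. Moreover, a zero term has nonzero neighbours of opposite signs, by the three-term Pl\"ucker relation. So the number of sign changes is locally constant there, and tightness follows.

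\begin{theorem}[{\cite[Theorem 1.2]{GKL}}]\label{thm:GKL}
For even $m$ and all $n$ and $k$, there is a positive matrix $Z$, the cyclically symmetric one, for which $\cA(Z)$ is homeomorphic to a closed $N$-ball.
\end{theorem}

Let $U(Z)$ be the interior of $\cA(Z)$ in $\RR^N$, and let $B(Z)=\cA(Z)\setminus U(Z)$ be its boundary.

\begin{lemma}\label{lem:interior}
If $(n,k,m)$ is tight, then $U(Z)=\{y\in\cA(Z):F_Z(y)>0\}$.
\end{lemma}

\begin{proof}
Tightness gives the inclusion $\supseteq$. The polynomial $f_{I,Z}$ is nonzero and has degree at most one in each entry of $y$, so it is harmonic. It is nonnegative on the open set $U(Z)$. By the minimum principle it has no zero there.
\end{proof}

\subsection{Recognizing manifolds}
Compact semi-algebraic sets can be triangulated compatibly with finitely many semi-algebraic subsets, and they are locally conical \cite[Chapter 9]{BCR}. We use the latter fact in the following form. Let $y_0\in B(Z)$ and let $R>0$ be small. Then the closed $R$-ball about $y_0$ is homeomorphic to the cone over its boundary sphere, by a map that preserves the distance to $y_0$ and identifies $\cA(Z)$ and $B(Z)$ with the cones over their intersections with the sphere. We call such an $R$ a \emph{conic radius}. Any smaller radius is conic as well.

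A polyhedron is a \emph{homology $p$-manifold} if it has the local integral homology of $\RR^p$ at every point.

\begin{theorem}[Cannon, Edwards {\cite{Cannon,Edwards}}; see {\cite[Section 10.4]{Davis}}]\label{thm:CE}
A triangulated homology $p$-manifold with $p\geq5$ is a topological manifold if and only if the link of each vertex of the triangulation is simply connected.
\end{theorem}

A closed subset $\Sigma$ of a manifold is \emph{$1$-LCC} if each neighbourhood $O$ of each point of $\Sigma$ contains a neighbourhood $O'$ such that all loops in $O'\setminus\Sigma$ contract in $O\setminus\Sigma$.

\begin{theorem}[\v Cernavski\u\i, Daverman; see {\cite[Section 7.6]{DV}}]\label{thm:LCC}
Let $p\geq5$. A closed $(p-1)$-manifold that is $1$-LCC in a topological $p$-manifold is locally flat.
\end{theorem}

The next two facts are standard. The second goes back to Fox \cite{Fox}.

\begin{lemma}\label{lem:ball}
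Let $N=4$ or $N\geq6$. A compact topological manifold $M$ whose interior is homeomorphic to $\RR^N$ is a closed ball.
\end{lemma}

\begin{proof}
The boundary has a collar \cite{Brown2}. So $\RR^N$ has cofinal systems of neighbourhoods of infinity of the forms $\partial M\times(0,\epsilon)$ and $S^{N-1}\times(r,\infty)$. Interleaving them shows that $\partial M$ is homotopy equivalent to $S^{N-1}$. By the Poincar\'e conjecture \cite{MT,Newman} it is a sphere. A parallel copy of $\partial M$ in the collar is a bicollared sphere in $\RR^N$. It bounds a ball \cite{Brown1}, and $M$ is this ball with a collar attached.
\end{proof}

\begin{lemma}\label{lem:Fox}
Let $\Lambda$ be a connected finite complex with $H_1(\Lambda)=0$. Suppose that $\Lambda$ is the union of two subcomplexes $\Lambda^+$ and $\Lambda^-$ whose inclusions in $\Lambda$ are null-homotopic. Then $\Lambda$ is simply connected.
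\end{lemma}

\begin{proof}
If $\Lambda^+\cap\Lambda^-$ is empty, then one of the two subcomplexes is $\Lambda$, and $\Lambda$ is contractible. Otherwise attach cones to $\Lambda$ along $\Lambda^+$ and $\Lambda^-$. The resulting space retracts onto $\Lambda$ and is homotopy equivalent to the suspension of $\Lambda^+\cap\Lambda^-$. So $\pi_1(\Lambda)$ embeds in a free group and is itself free. Its abelianization vanishes, so it is trivial.
\end{proof}

\section{Deforming the matrix $Z$}\label{sec:deform}

Throughout Sections \ref{sec:deform} and \ref{sec:links} we assume that $(n,k,m)$ is tight.

\subsection{An estimate at the vertices}
Fix a Riemannian metric on $\Gr(k,n)$.

\begin{lemma}\label{lem:vertex}
Let $\mathcal K$ be a compact set of totally positive $n\times d$ matrices, and let $J$ be a $k$-subset of $[n]$. There is a constant $c$ such that
\[
\dist(C,E_J)\leq c\,|\pi_Z(C)-v_J(Z)|\qquad\text{for all } C\in\Gr^{\geq0}(k,n)\text{ and } Z\in\mathcal K.
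\]
\end{lemma}

\begin{proof}
We first show that $\pi_Z(C)=v_J(Z)$ forces $C=E_J$. For $j\in J$ there is $w\in C$ with $(w-e_j)Z=0$, where $e_j$ is the standard basis vector. Changing one entry creates at most two sign changes, so $\var(w-e_j)\leq k+1<d$. By \eqref{eq:GK} we get $w=e_j$. Hence $C=E_J$.

Suppose now that the lemma fails. Then there are $C_\nu\neq E_J$ and $Z_\nu\to Z$ with
\[
|\pi_{Z_\nu}(C_\nu)-v_J(Z_\nu)|\,/\dist(C_\nu,E_J)\to0.
\]
By compactness and the first paragraph, $C_\nu\to E_J$. Represent $C_\nu$ by the matrix that has the identity in columns $J$, and index its rows by $J$. Let $D_\nu$ be this matrix with the columns $J$ replaced by zeros. Along a subsequence, $D_\nu/|D_\nu|$ converges to some $D\neq0$. The differential of $\pi_Z$ at $E_J$ kills $D$, which means that the rows of $DZ$ lie in the row span of $Z_J$. Choose a nonzero row $j$ of $D$. Changing its entries in positions $J$, we obtain a vector $w\neq0$ with $wZ=0$.

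For $i\notin J$, let $p(i)$ be the number of elements of $J$ strictly between $i$ and $j$. The minor of $C_\nu$ in columns $(J\setminus j)\cup i$ equals $(-1)^{p(i)}(D_\nu)_{j,i}$. Hence $(-1)^{p(i)}w_i\geq0$. This prescribes a weak sign for $w$ on each of the $k+1$ gaps of $J$, some of which may be empty. The prescribed sign flips across each element of $J\setminus j$ and does not flip across $j$. Insert an entry of the prescribed sign in every gap, which cannot decrease $\var(w)$. The new sequence has one sign change across each element of $J\setminus j$ and at most two across $j$. So $\var(w)\leq k+1<d$, contradicting \eqref{eq:GK}.
\end{proof}

\subsection{Transporting the interior}
A point of $\cA(Z)$ has many preimages $C$, and they suggest different motions when $Z$ moves. The estimates below hold for each of these motions and are convex, so the motions can be averaged.

\begin{proposition}\label{prop:flow}
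Let $(Z_t)_{t\in[0,1]}$ be a smooth path of totally positive matrices. There are a constant $c$ and diffeomorphisms $\Phi_{s,t}\colon U(Z_s)\to U(Z_t)$, with $\Phi_{s,t}(y)$ continuous in $(y,s,t)$, such that $y'=\Phi_{s,t}(y)$ satisfies
\begin{enumerate}
\item $|y'-y|\leq c\,|t-s|$;
\item $e^{-c}F_{Z_s}(y)\leq F_{Z_t}(y')\leq e^{c}F_{Z_s}(y)$;
\item $e^{-c}|y-v_J(Z_s)|\leq|y'-v_J(Z_t)|\leq e^{c}|y-v_J(Z_s)|$ for every $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $C\in\Gr^{\geq0}(k,n)$, call $\gamma_C(t):=\pi_{Z_t}(C)$ the \emph{track} of $C$. Put $\cU:=\{(y,t):y\in U(Z_t)\}$.

We first check that $\cU$ is open in $\RR^N\times[0,1]$. Let $(y,t_0)\in\cU$, with $y=\gamma_C(t_0)$. Choose an open ball $O$ about $y$ such that, for $t$ near $t_0$, the function $F_{Z_t}$ has no zero on $O$ and $\gamma_C(t)\in O$. For such $t$ the connected set $O$ meets $\cA(Z_t)$ and misses $B(Z_t)$. So $O\subset U(Z_t)$.

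Let $\psi$ range over the finitely many functions $\log F_{Z_t}(y)$ and $\log|y-v_J(Z_t)|$. They are smooth on $\cU$, by Lemma \ref{lem:interior} and because $F_{Z_t}$ vanishes at the vertices. We claim that there is $c$ such that
\begin{equation}\label{eq:tracks}
|\gamma_C'(t)|<c\qquad\text{and}\qquad\Big|\frac{d}{dt}\psi(\gamma_C(t),t)\Big|<c\qquad\text{whenever }(\gamma_C(t),t)\in\cU .
\end{equation}
The first bound follows from compactness. Every minor of $Z_t$ is positive, so the logarithmic derivatives of these minors have a common bound. The same bound holds for any nonzero nonnegative linear combination of them. By \eqref{eq:subfree}, this gives the claim for $\log F_{Z_t}$. Finally, $\gamma_C'(t)$ is a smooth function of $(C,t)$. With Lemma \ref{lem:vertex} we obtain constants $c_1,c_2$ such that
\[
|\gamma_C'(t)-\gamma_{E_J}'(t)|\leq c_1\dist(C,E_J)\leq c_2\,|\gamma_C(t)-\gamma_{E_J}(t)|.
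\]
This gives the claim for $\log|y-v_J(Z_t)|$.

Every point of $\cU$ lies on a track. By \eqref{eq:tracks}, at every point of $\cU$ there is thus a vector $\xi\in\RR^N$ with
\begin{equation}\label{eq:convex}
|\xi|<c\qquad\text{and}\qquad|\partial_t\psi+\xi\cdot\nabla_y\psi|<c\quad\text{for all }\psi .
\end{equation}
The same vector satisfies \eqref{eq:convex} at nearby points, and the conditions are convex in $\xi$. A partition of unity gives a smooth field $\xi(y,t)$ on $\cU$ that satisfies \eqref{eq:convex} everywhere.

Along a solution of $y'=\xi(y,t)$, the function $F_{Z_t}(y)$ stays above some $\epsilon>0$. The set $\{(y,t):y\in\cA(Z_t),\ F_{Z_t}(y)\geq\epsilon\}$ is compact, and it lies in $\cU$ by Lemma \ref{lem:interior}. So all solutions exist on the whole of $[0,1]$. Let $\Phi_{s,t}$ be the resulting flow. Integrating \eqref{eq:convex} gives (1), (2) and (3).
\end{proof}

Joining $Z$ to the matrix of Theorem \ref{thm:GKL}, normalized by Lemma \ref{lem:TP}, we recover the statement about the interior, which for $m=4$ is due to \cite{ELT}.

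\begin{cor}\label{cor:open}
The interior $U(Z)$ is homeomorphic to $\RR^N$.
\end{cor}

\subsection{Pushing off the boundary}
The semigroup moves $\Gr^{\geq0}(k,n)$ into its interior, but it does not act on $\cA(Z)$. We let it act on $Z$ instead and transport the result back.

\begin{proposition}\label{prop:push}
There is a homotopy $\Psi_s\colon\cA(Z)\to\cA(Z)$, $s\in[0,1]$, such that $\Psi_0$ is the identity and $\Psi_s(\cA(Z))\subset U(Z)$ for all $s>0$.
\end{proposition}

\begin{proof}
Choose $\epsilon>0$ so small that $Z_s:=g(\epsilon s)^{-1}Z$ is totally positive for $s\in[0,1]$. We have $CZ=(Cg(\epsilon s))Z_s$. By \eqref{eq:semigroup}, \eqref{eq:subfree} and Lemma \ref{lem:interior}, it follows that $\cA(Z)\subset U(Z_s)$ for $s>0$. Apply Proposition \ref{prop:flow} to the path $Z_s$. For $s>0$, let $\Psi_s$ be the restriction of $\Phi_{s,0}$ to $\cA(Z)$, and let $\Psi_0$ be the identity. The homotopy is continuous for $s>0$. It is continuous at $s=0$ because $|\Psi_s(y)-y|\leq cs$.
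\end{proof}

\section{Links of boundary points}\label{sec:links}

Fix $Z$ and abbreviate $\cA(Z),U(Z),B(Z),F_Z$ to $\cA,U,B,F$. We assume $N\geq4$. Let $y_0\in B$, let $R$ be a conic radius, and let $S_r$ be the sphere of radius $r\leq R$ about $y_0$. Put
\[
L:=\cA\cap S_r,\qquad\Lambda:=B\cap S_r,\qquad P:=\{y\in B:0<|y-y_0|\leq R\}.
\]
Up to homeomorphism, the pair $(L,\Lambda)$ does not depend on $r$. The inclusion $\Lambda\subset P$ is a homotopy equivalence.

\subsection{Homology of the links}

\begin{proposition}\label{prop:homology}
The spaces $L$ and $L\setminus\Lambda$ are contractible, and $\Lambda$ has the integral homology of $S^{N-2}$. In particular $B$ is a homology $(N-1)$-manifold.
\end{proposition}

\begin{proof}
Let $O$ be an open subset of $\cA$. For small $s>0$, the homotopy $\Psi$ moves any given compact subset of $O$ into $O\cap U$ within $O$, and it keeps points of $U$ in $U$. So the inclusion $O\cap U\subset O$ is a weak homotopy equivalence. Apply this to the open cone $O=\{y\in\cA:|y-y_0|<R\}$ and to $O\setminus\{y_0\}$. Both meet $U$ in a copy of $(L\setminus\Lambda)\times(0,R)$. Hence $L\setminus\Lambda$, $L$ and the cone are weakly equivalent, and the first two are contractible.

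The set $L\setminus\Lambda$ is open in $S_r$. By Poincar\'e duality,
\[
\widetilde H^{j-1}(\Lambda)\cong H^j(L,\Lambda)\cong H^j_c(L\setminus\Lambda)\cong H_{N-1-j}(L\setminus\Lambda).
\]
The last group is $\mathbb Z$ for $j=N-1$ and vanishes otherwise.
\end{proof}

To study $\pi_1(\Lambda)$ we move loops in the interior, very close to $B$, and then project them to $B$. The compact polyhedron $B$ is a retract of a neighbourhood in $\RR^N$. Fix such a retraction $\rho$. Since $B$ is the zero set of $F$ in the compact set $\cA$, for every $\delta>0$ there is $\epsilon(\delta)>0$ such that
\begin{equation}\label{eq:retract}
y\in\cA\ \text{ and }\ F(y)<\epsilon(\delta)\quad\Longrightarrow\quad\rho(y)\text{ is defined and }|\rho(y)-y|<\delta .
\end{equation}

\subsection{Points that are not vertices}
Rescaling the columns of $C$ moves any such point in a definite direction, whichever preimage $C$ we choose.

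\begin{lemma}\label{lem:torus}
Suppose that $y_0\in B$ is not a vertex. There are an affine function $h$ on $\RR^N$ with $h(y_0)=0$, constants $R,c>0$, and a smooth flow $(\Theta_t)_{t\in\RR}$ on $U$ such that
\begin{enumerate}
\item $|\Theta_t(y)-y|\leq c|t|$ and $F(\Theta_t(y))\leq e^{c|t|}F(y)$;
\item $\frac{d}{dt}h(\Theta_t(y))\geq1$ whenever $|\Theta_t(y)-y_0|\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y_0=[\Id_k\,|\,y_0]$, and let $T$ be the set of $i$ such that the row $Z_i$ lies in the row span of $Y_0$. These rows span a proper subspace of that row span, since $y_0$ is not a vertex. Choose a row vector $\alpha\in\RR^k$ with $\alpha Y_0$ outside this subspace. For a column vector $\beta\in\RR^m$, put
\[
\omega(y):=Z\begin{bmatrix}-y\beta\\ \beta\end{bmatrix}\in\RR^n .
\]
Choose $\beta$ generic, so that $\omega_i(y_0)\neq0$ for all $i\notin T$. Define $h(y):=\alpha(y-y_0)\beta$.

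Represent $C\in\Gr^{\geq0}(k,n)$ by the matrix with $CZ=[\Id_k\,|\,y]$, where $y=\pi_Z(C)$. Let $a$ be a diagonal matrix with entries $a_i\in[-1,1]$. The curve $\pi_Z(Ce^{ta})$ lies in $\cA$, and its velocity at $t=0$ is
\[
\xi=CaZ\begin{bmatrix}-y\\ \Id_m\end{bmatrix}.
\]
These vectors are bounded uniformly in $C$ and $a$. The logarithmic derivative of each nonzero $\Delta_J(Ce^{ta})$ has absolute value at most $k$. By \eqref{eq:subfree}, we get $|\xi\cdot\nabla\log F|\leq2k|\cI|$ when $y\in U$. Also $\xi\cdot\nabla h=\sum_ia_i(\alpha C)_i\,\omega_i(y)$. Taking $a_i=\sgn((\alpha C)_i\,\omega_i(y))$, we obtain
\[
\xi\cdot\nabla h=\theta(C):=\sum_i|(\alpha C)_i\,\omega_i(y)| .
\]

Suppose that $\pi_Z(C)=y_0$. Then $(\alpha C)Z=\alpha Y_0$, so $(\alpha C)_i\neq0$ for some $i\notin T$, and therefore $\theta(C)>0$. The function $\theta$ is continuous on the compact set $\Gr^{\geq0}(k,n)$. After rescaling $\alpha$, we may thus choose $R$ such that $\theta(C)>1$ whenever $|\pi_Z(C)-y_0|\leq R$.

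As in Proposition \ref{prop:flow}, a partition of unity gives a smooth field $\xi$ on $U$ for which $|\xi|$ and $|\xi\cdot\nabla\log F|$ are bounded, and $\xi\cdot\nabla h>1$ within distance $R$ of $y_0$. The sets $\{y\in\cA:F(y)\geq\epsilon\}$ are compact subsets of $U$, so this field is complete. Its flow has the required properties.
\end{proof}

\begin{proposition}\label{prop:nonvertex}
If $y_0\in B$ is not a vertex, then $\Lambda$ is simply connected.
\end{proposition}

\begin{proof}
Take $h,R,c$ and $\Theta$ from Lemma \ref{lem:torus}. Shrink $R$ to a conic radius, and enlarge $c$ so that $c\geq1$ and $h$ is $c$-Lipschitz. Put
\[
\tau=\frac{R}{4c},\qquad r=\frac{\tau}{2c},\qquad\delta=\frac{r}{8c^2}.
\]
Let $\Lambda=B\cap S_r$, and let $\Lambda^+$ and $\Lambda^-$ be its parts where $h\geq0$ and $h\leq0$. They are subcomplexes in a suitable triangulation. By Proposition \ref{prop:homology} and Lemma \ref{lem:Fox}, it suffices to show that each is null-homotopic in $P$. We treat $\Lambda^+$. For $\Lambda^-$, replace $h$ by $-h$ and $\Theta_t$ by $\Theta_{-t}$.

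Choose $s_1>0$ such that $|\Psi_s(y)-y|<\delta$ and $e^{c\tau}F(\Psi_s(y))<\epsilon(\delta)$ for all $y\in B$ and $s\leq s_1$. Let $K=\{y\in B:|y-y_0|\leq r\}$, which is a cone and hence contractible. By \eqref{eq:retract} we can define
\[
H\colon K\times[0,\tau]\to B,\qquad H(y,t):=\rho\big(\Theta_t(\Psi_{s_1}(y))\big).
\]
Since $r+2\delta+c\tau<R$, all points involved stay within distance $R$ of $y_0$. Therefore
\[
|H(y,t)-y|\leq ct+2\delta\qquad\text{and}\qquad h(H(y,t))\geq h(y)+t-2c\delta .
\]

Let $y\in\Lambda^+$. If $t\leq r/(2c)$, the first inequality gives $|H(y,t)-y|<r$. If $t\geq r/(2c)$, the second gives $h(H(y,t))>0$. In both cases $H(y,t)\neq y_0$. The path $s\mapsto\rho(\Psi_s(y))$, for $s\leq s_1$, joins $y$ to $H(y,0)$ and moves by less than $2\delta<r$. So the inclusion of $\Lambda^+$ is homotopic in $P$ to $H(\cdot,\tau)|_{\Lambda^+}$.

Finally, every $y\in K$ satisfies $h(H(y,\tau))\geq-cr+\tau-2c\delta>0$. Thus $H(\cdot,\tau)$ maps the whole of the contractible set $K$ into $P$. Its restriction to $\Lambda^+$ is null-homotopic.
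\end{proof}

\subsection{Vertices}
Rescaling columns fixes the vertices. For these we compare with the cyclically symmetric amplituhedron.

\begin{proposition}\label{prop:vertex}
If $y_0=v_J(Z)$, then $\Lambda$ is simply connected.
\end{proposition}

\begin{proof}
Let $Z'$ be a totally positive matrix for which $\cA':=\cA(Z')$ is a closed ball. Write $U'$, $F'$ and $y_0'$ for its interior, for $F_{Z'}$ and for $v_J(Z')$. By invariance of domain, $B(Z')$ is the boundary sphere of this ball. Proposition \ref{prop:flow} gives a diffeomorphism $\Phi\colon U\to U'$ and a constant $\kappa\geq1$ such that both ratios
\[
F'(\Phi(y))/F(y)\qquad\text{and}\qquad|\Phi(y)-y_0'|/|y-y_0|
\]
lie in $[1/\kappa,\kappa]$.

Choose a chart $\RR^{N-1}\times[0,\infty)$ of $\cA'$, with origin $y_0'$, whose image lies within distance $R/(2\kappa)$ of $y_0'$. Choose $r\leq R/2$ so small that the chart contains the compact set
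\[
Q:=\{y\in\cA':r/(2\kappa)\leq|y-y_0'|\leq2\kappa r\}.
\]
Let $\gamma$ be a loop in $\Lambda=B\cap S_r$. For small $s>0$, the loop $\gamma_s:=\Phi\circ\Psi_s\circ\gamma$ lies in $Q\cap U'$. The maximum of $F'$ on $\gamma_s$ tends to $0$ with $s$. Since $Q$ is compact and misses the origin, there are $0<a<b$, independent of $s$, such that for small $s$ the loop $\gamma_s$ lies in
\[
M_s:=\{x\in\RR^{N-1}:a\leq|x|\leq b\}\times(0,\eta_s],\qquad\text{where }\eta_s\to0\text{ as }s\to0 .
\]
This set is simply connected, because $N-2\geq2$. So $\gamma_s$ bounds a singular disk in $M_s\subset U'$.

On $M_s$, the distance to $y_0'$ is at most $R/(2\kappa)$, and it has a positive lower bound independent of small $s$. Moreover $F'$ tends to $0$ uniformly on $M_s$. Apply $\Phi^{-1}$ to the disk. We obtain a disk bounded by $\Psi_s\circ\gamma$, on which the distance to $y_0$ lies in a fixed interval $[r_0,R/2]$ with $r_0>0$, and on which $F$ tends to $0$ uniformly. By \eqref{eq:retract}, for small $s$ the retraction $\rho$ maps this disk into $P$. Its boundary becomes $\rho\circ\Psi_s\circ\gamma$, which is homotopic to $\gamma$ in $P$ through the loops $\rho\circ\Psi_{s'}\circ\gamma$ with $s'\leq s$. So $\gamma$ contracts in $P$, and hence in $\Lambda$.
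\end{proof}

We can now prove the main results.

\begin{proof}[\bf Proof of Theorem \ref{thm:criterion}]
If $k=1$, then $\cA$ is a polytope. Let $k\geq2$, so that $N$ is even and at least $4$. By Corollary \ref{cor:open} and Lemma \ref{lem:ball}, it suffices to show that $\cA$ is a topological manifold with boundary $B$.

Suppose first that $N=4$. Let $y_0\in B$. Since $\Lambda\times(0,R)$ is open in $B$, Proposition \ref{prop:homology} shows that $\Lambda$ is a polyhedral homology $2$-manifold with the homology of $S^2$. So it is a polyhedral $2$-sphere in $S_r\cong S^3$. The set $L$ is the closure of one of its complementary components, and is a $3$-ball by Alexander's theorem. The cone over $L$ is then a half-ball neighbourhood of $y_0$.

Suppose now that $N\geq6$. Triangulate the pair $(\cA,B)$. The link in $B$ of a vertex of this triangulation is homotopy equivalent to the space $\Lambda$ at that point. By Propositions \ref{prop:homology}, \ref{prop:nonvertex} and \ref{prop:vertex} and Theorem \ref{thm:CE}, the polyhedron $B$ is a closed topological $(N-1)$-manifold.

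Let $\mathcal D$ be the double of $\cA$ along $B$. Away from $B$ it is a manifold. Near a point of $B$ it is the cone over $L\cup_\Lambda L$. Since $L$ is contractible, this space is homotopy equivalent to the suspension of $\Lambda$. It is therefore simply connected, with the homology of $S^{N-1}$. By Theorem \ref{thm:CE}, $\mathcal D$ is a topological $N$-manifold.

In each such cone neighbourhood, the complement of $B$ consists of two copies of $(L\setminus\Lambda)\times(0,R)$, and both are contractible. So $B$ is $1$-LCC in $\mathcal D$, and it is locally flat by Theorem \ref{thm:LCC}. In a flattening chart the two open half-spaces are connected, and both copies of $U$ meet the chart. Each copy of $U$ thus meets the chart in exactly one open half-space. Hence $\cA$ is a manifold with boundary $B$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Combine Theorems \ref{thm:criterion} and \ref{thm:tight}.
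\end{proof}

\section{Larger values of $m$}\label{sec:large}

We now show that tightness fails for $m\geq6$.

\begin{proof}[\bf Proof of Theorem \ref{thm:counter}]
Here $k=2$ and $n=m+3\geq9$. By Cramer's rule, the left kernel of $Z$ is spanned by a vector $w$ whose entries are nonzero and alternate in sign. Rescaling the rows of $Z$ by positive numbers changes neither $\cA(Z)$ nor the zero set of $F_Z$. So we may assume that $w_i=(-1)^i$.

For $\epsilon\geq0$, let $C_\epsilon$ be the $2\times n$ matrix
\[
C_\epsilon=\begin{bmatrix}1&1&1&1&1&1&1&1&1&\cdots&1\\ 1+\epsilon&1&2&3&3&4&5&5&6&\cdots&n-3\end{bmatrix},
\]
with columns $c_1,\dots,c_n$. The matrix $C_0$ is totally nonnegative, and no three of its columns are parallel. The complement of each $I\in\cI$ has three elements, so it supports a positive minor of $C_0$. By \eqref{eq:subfree}, no boundary minor vanishes at $\pi_Z(C_0)\in\cA(Z)$. It remains to show that $\pi_Z(C_\epsilon)\notin\cA(Z)$ for small $\epsilon>0$.

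Suppose that $\pi_Z(C_\epsilon)=\pi_Z(C')$ with $C'\in\Gr^{\geq0}(2,n)$, and represent $C'$ so that $C'Z=C_\epsilon Z$. The first two columns of this product have positive determinant when $\epsilon$ is small. So the minors of $C'$, which share a weak sign, are nonnegative. The columns of $C'$ are $c_i+(-1)^i\lambda$ for some $\lambda\in\RR^2$. With $u_i=c_i+c_{i+1}$, we have
\[
\Delta_{\{i,i+1\}}(C')=\Delta_{\{i,i+1\}}(C_\epsilon)+(-1)^i\det(\lambda,u_i).
\]
Now $u_1=(2,2+\epsilon)$, $u_4=(2,6)$ and $u_7=(2,10)$. So $u_4=\mu u_1+(1-\mu)u_7$ for some $\mu\in(0,1)$. The terms in $\lambda$ cancel in the sum
\[
\mu\,\Delta_{\{1,2\}}(C')+\Delta_{\{4,5\}}(C')+(1-\mu)\,\Delta_{\{7,8\}}(C')=-\mu\epsilon<0 .
\]
This is a contradiction.
\end{proof}

These amplituhedra have $n=d+1$, so they are balls by \cite{BGPZ}. Tightness is thus sufficient, but not necessary, for an amplituhedron to be a ball.

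\section{Future directions}\label{sec:future}

\subsection{General $m$}
The averaging in Proposition \ref{prop:flow} works because one function $F_Z$ detects the boundary and satisfies the same estimate at every preimage $C$. For $m\geq6$ one would need further functions with both properties. If they do not exist, different parts of a fiber of $\pi_Z$ may prescribe incompatible motions, and the topology could then depend on $Z$.

\subsection{Faces}
Our homeomorphism is not explicit, and we do not know whether it can be made to respect the zero sets of the individual boundary minors. The maps in Proposition \ref{prop:flow} need not extend to the boundary. It would be interesting to choose them so that they do. One could then ask whether a natural stratification makes $\cA_{n,k,4}(Z)$ a regular CW complex.

\subsection{Related spaces}
The momentum amplituhedron and the one-loop amplituhedron are also images of nonnegative spaces under maps that depend on positive external data. To apply our argument to them, one needs a subtraction-free description of the boundary, a connected space of external data, and one choice of data for which the space is known to be a ball.

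\end{document}
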